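# A Computational Barrier for Estimating Gaussian Graphical Models of Degree Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we ask whether a sparse Gaussian graphical model can be estimated at the minimax rate in polynomial time when nothing is assumed about its eigenvalues or edge strengths. For a $p$-dimensional model on an unknown graph of bounded degree, $O(p\log p)$ observations give a small total variation error if computation is unrestricted. Under cryptographic assumptions, we show that no efficient estimator does as well, even if the degree is three and the estimator may return a dense matrix. Specifically, subexponential hardness of learning parities with noise rules out $p\,\mathrm{polylog}(p)$ observations, and exponential hardness of continuous learning with errors rules out $p^{1+o(1)}$ observations. The gaps persist at every larger polynomial sample size, under Hellinger and Kullback–Leibler loss. A third assumption, which we support with an unconditional low-degree bound, gives a barrier $p^{1+c}$ with one constant $c>0$ for all polynomial running times. Finally, we extend the results to sparse covariance matrices.

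## 1. Introduction

An unrestricted Gaussian distribution on $\mathbb R^p$ has about $p^2/2$ parameters, and estimating it requires order $p^2$ observations. The standard remedy, going back to Dempster (1972), is to assume that the precision matrix is sparse, so that each variable interacts directly with only a few others. The fitted distribution is then used to compute probabilities, simulate data or classify observations. These uses call for accuracy in total variation or Kullback–Leibler divergence.

Let $X_1,\dots,X_n$ be independent observations from $P=N(0,\Theta^{-1})$, where the graph of nonzero off-diagonal entries of $\Theta$ is unknown and has bounded degree. Devroye et al. (2020, Theorem 1.4) showed that some estimator $\hat P$ satisfies

$$\mathbb E\,\mathrm{TV}(\hat P,P)\le C\sqrt{p\log p/n}. \tag{1.1}$$

This rate is optimal up to the logarithm and needs no other condition on $\Theta$. However, it is obtained by a minimum distance argument over all candidate graphs, which gives no efficient algorithm.

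The known efficient methods make additional assumptions. If the eigenvalues of $\Theta$ are bounded above and below, $\ell_1$-penalized likelihood attains the rate in (1.1); see Rothman et al. (2008). If the degree is $d$ and all nonzero partial correlations are at least $\kappa$ in absolute value, Misra et al. (2020) recover the graph from $O(d\kappa^{-2}\log p)$ observations in time $p^{O(d)}$. Kelner et al. (2020) obtain a fixed polynomial running time for attractive and walk-summable models. Neither assumption is innocuous. A random walk already violates the first, and a weak edge can have a large effect on an ill-conditioned distribution.

The known lower bounds do not cover this setting. Zhang et al. (2014) and Gupte et al. (2024) proved hardness of sparse regression when the output must be sparse. Buhai et al. (2024) and Kelner et al. (2024) gave evidence of a gap quadratic in the sparsity for unrestricted outputs. Brennan et al. (2021) studied a testing problem for graphical models in restricted models of computation. In such regression and testing problems, the difficulty is the search for a neighborhood of growing size. At constant degree that search takes polynomial time, and each variable can be regressed on the others at the optimal rate. Two questions therefore remain. (i) Can (1.1) be attained in polynomial time for all models of bounded degree? (ii) Can it be attained when the covariance matrix is the sparse one?

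Our first contribution is a negative answer to both questions at degree three. It holds under either of two established hardness assumptions and places no restriction on the matrix that the estimator returns. To our knowledge, it is the first computational gap for Gaussian graphical models of constant degree, and the first that persists when the sample size exceeds the dimension.

Our second contribution is the reduction behind these results. We build a similarity matrix from the public part of a cryptographic instance and use it as the precision matrix of a vector of regressors. A pseudorandom coefficient vector then has almost the same effect as a sparse one. Stacking many such regressions and replacing each variable by a path gives a graphical model of degree three.

Several ingredients come from earlier work. Alman and Williams (2017) used polynomial interpolation to write the matrix of parities as a low-rank matrix plus a sparse one, and our sparse representation uses the same idea. Polynomials were used to track periodic signals in lattice-based reductions by Diakonikolas et al. (2022) and Tiegel (2023). Converting the input of a reduction into Gaussian observations follows Ma and Wu (2015) and Brennan et al. (2018). Replacing a vertex by a path is a classical way of reducing degree.

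Section 2 states the main lower bounds, and Section 3 presents the reduction. Section 4 obtains an exponent that is independent of the running time. Section 5 treats sparse covariance matrices, and Section 6 concludes. The conditions and all proofs are in the Appendix.

## 2. Sparse Gaussian Models and Lower Bounds

### 2.1. Model and Notation

Let $\mathcal G_p(n)$ be the set of distributions $N(0,\Theta^{-1})$ on $\mathbb R^p$ such that $\Theta$ has at most three nonzero off-diagonal entries in each row and has condition number at most $n^{60}$. The last restriction only strengthens a lower bound. An *estimator* is a randomized algorithm that maps $n$ observations to any positive definite matrix, and hence to a centered Gaussian distribution $\hat P$.

We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. Our loss is $H^2(P,Q)=1-\int\sqrt{dP\,dQ}$. Recall that $H$ is a metric, that it does not increase under measurable maps, and that

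$$H^2\le \mathrm{TV}\le\sqrt2\,H,\qquad 2H^2\le \mathrm{KL}, \tag{2.1}$$

with either order of the arguments in KL. By (1.1), the loss $H^2=O_P(p\log p/n)$ is attainable.

Let $K\ge2$ and $g=g(p)\ge1$. We call $g$ a *$K$-barrier* if

$$\liminf_{p\to\infty}\ \inf_{P\in\mathcal G_p(n)}\Pr\Big\{H^2(\hat P,P)\le(1-\eta)\frac{pg}{n}\Big\}=0 \tag{2.2}$$

holds for every $\eta\in(0,1)$, every polynomial-time computable $n=n(p)$ with $pg\le n\le p^K$, and every estimator with running time at most $p^K$. In other words, such estimators miss the rate $p/n$ by a factor $g$.

Time is counted in bit operations, and real inputs are read through their binary expansions. As is customary, we describe algorithms with exact real numbers. Each operation that we use can be carried out to $B$ digits in time polynomial in $B$ and the size of its input.

### 2.2. Lower Bounds from Noisy Phase Problems

Our hardness assumptions have a common form. A *noisy phase problem* of size $m$ consists of three independent random objects, namely an attribute $a$, a secret $s$ and a noise variable $\omega$, together with a phase function $\chi(a,s)$. Both $\chi$ and $\omega$ take values in the complex unit circle, and $\omega$ has the same law as its conjugate. All of these can be sampled or evaluated in time polynomial in $m$.

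A test receives pairs $(a_i,y_i)$, $i=1,\dots,N$, with independent attributes. Under the *planted* hypothesis,

$$y_i=\chi(a_i,s)\,\omega_i$$

for one secret $s$ and independent noise variables $\omega_i$. Under the *null* hypothesis, the $y_i$ are independent, uniform on the circle, and independent of the attributes. The *advantage* of a test is the difference between its probabilities of declaring "planted" under the two hypotheses. Two such problems are standard.

*Learning parities with noise (LPN).* Here $a$ and $s$ are uniform on $\{0,1\}^m$, and $\chi=(-1)^{a^\top s}$. The noise equals $-1$ with probability $1/20$ and $1$ otherwise. In this problem the null labels are uniform on $\{\pm1\}$.

*Continuous learning with errors (CLWE).* Here $a\sim N(0,I_m)$, $s$ is uniform on the unit sphere, and $\chi=\exp(\mathrm i\sqrt{8\pi m}\,a^\top s)$. The argument of $\omega$ is $N(0,2\pi/m^2)$. This is the problem of Bruna et al. (2021) with parameters $\gamma=2\sqrt m$ and $\beta=1/m$.

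Condition (C1) in Appendix A says that LPN cannot be solved in time $2^{m^b}$ for some $b\in(1/2,1)$. Condition (C2) says that CLWE requires exponential time.

**Theorem 1.** *Under Condition (C1), for every $\theta\in(0,2-1/b)$ and every $K$, the function $g=\exp\{(\log p)^\theta\}$ is a $K$-barrier.*

**Theorem 2.** *Under Condition (C2), for every $K$ there is $c>0$ such that $g=p^c$ is a $K$-barrier.*

To interpret these results, take $n=\lceil pg\rceil$ and apply (2.1). Under (C1), no polynomial-time estimator can guarantee $\mathrm{TV}\le0.99$ with probability $0.01$ from $p\,\mathrm{polylog}(p)$ observations. Under (C2), none can do so from $p^{1+o(1)}$ observations. For larger $n$, the worst-case Kullback–Leibler loss exceeds $pg/n$.

**Remark 1.** The graphs in our construction consist of a known union of paths and an unknown matching. Theorems 1 and 2 therefore hold on this smaller class.

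## 3. The Reduction

### 3.1. A Similarity Matrix That Creates Sparsity

Condition (C5) requires that, apart from an $\varepsilon$ fraction of pairs, $\chi(a,s)$ is almost exactly a linear function of $r=o(N)$ features $\psi(a)$. Let $\Psi$ be the $N\times r$ matrix with rows $\psi(a_i)^\top$. From the similarity matrix $\Psi\Psi^\top$, define

$$\Gamma=(I_N+N^6\Psi\Psi^\top)^{-1}. \tag{3.1}$$

A regressor $V\sim N(0,\Gamma)$ is nearly orthogonal to the columns of $\Psi$. Hence the dense vector $f=(\chi(a_i,s))_{i\le N}$ acts on $V$ like a vector with about $\varepsilon N$ nonzero entries. A minimax estimator pays for only $\varepsilon N$ parameters, whereas an efficient algorithm sees $N$ apparently random ones.

We use many secrets with the same regressors, so that these parameters account for most of the model. Set

$$R=N^2,\quad d_W=\lceil2\varepsilon N\rceil,\quad d_V=2\lceil2\varepsilon R\rceil+N,\quad p=2Rd_W+Nd_V,$$

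$$q=2R+N,\qquad \mu=\varepsilon^{1/4},\qquad \tau=\mu/(2\sqrt n).$$

Under Condition (C4), for large $m$,

$$8N^{5/2}\le p\le9\varepsilon N^3\le N^3. \tag{3.2}$$

### 3.2. Construction of the Test

For a complex $R\times N$ matrix $F$, let $F^\circ$ be the real $2R\times N$ matrix that stacks its real and imaginary parts. Given an estimator and the pairs $(a_i,y_i)$, $i\le N$, the test proceeds as follows.

1. Draw $k$ uniformly from $\{1,\dots,R\}$ and put $y_{ki}=y_i$. For each $j\ne k$, draw a new secret $s_j$ and new noise, and put $y_{ji}=\chi(a_i,s_j)\omega_{ji}$.

2. Form the matrix $\xi$ with entries $\xi_{ji}=y_{ji}\zeta_{ji}$, where the $\zeta_{ji}$ are independent copies of the variable in Lemma 1.

3. Draw an $N\times n$ matrix $\mathbf V$ with independent $N(0,\Gamma)$ columns and a $2R\times n$ standard Gaussian matrix $G$. If $\|\mathbf V\|>2\sqrt n$, declare "null". Otherwise put
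$$\mathbf W=\frac{\xi^\circ\mathbf V}{2\sqrt n}+G\Big(I_n-\frac{\mathbf V^\top\mathbf V}{4n}\Big)^{1/2}.$$

4. Let $A$ be the matrix of Lemma 2 for $2R$ paths with $d_W$ nodes and $N$ paths with $d_V$ nodes. Let $W_t,V_t$ be the columns of $\mathbf W,\mathbf V$, and draw independent $U_t\sim N(0,I_{p-q})$. Put $X_t=A(W_t^\top,V_t^\top,U_t^\top)^\top$.

5. Run the estimator on $X_1,\dots,X_n$. Declare "null" if it fails to return a positive definite matrix within its time bound. Otherwise, for $X\sim\hat P$, split $A^{-1}X$ into blocks $(W,V,U)$ and let $\hat M$ be the population regression matrix of $W$ on $V$.

6. Define $\hat F$ by $\hat F^\circ=\hat M/\tau$, and let $\hat f_k^\top$ be its $k$-th row. Declare "planted" if and only if $\|\Gamma^{1/2}(y-\hat f_k)\|^2\le N/4$.

The running time is polynomial in $N$, $n$ and the running time of the estimator.

**Theorem 3.** *Suppose that a noisy phase problem satisfies Conditions (C4) and (C5). Fix $\eta\in(0,1)$, and let $1\le g\le\varepsilon^{-1/4}$ and $n\ge pg$. As $m\to\infty$, the advantage of the above test is at least*

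$$\inf_{P\in\mathcal G_p(n)}\Pr\{H^2(\hat P,P)\le(1-\eta)pg/n\}-o(1).$$

This theorem is unconditional. The test never needs the sparse representation, which depends on the unknown secret. That representation enters only the analysis, where it shows that the $X_t$ are nearly a sample from a member of $\mathcal G_p(n)$.

## 4. An Exponent Independent of the Running Time

The exponent $c$ in Theorem 2 decreases with $K$. To obtain a single exponent, we use a problem whose secret has much larger dimension than its attributes.

*The cubic problem.* The attribute $a=(u,v,w)$ consists of three independent $N(0,I_m)$ vectors. The secret is an $m\times m\times m$ array of independent $N(0,1)$ entries. The noise is as in CLWE, and

$$\chi=\exp\Big(\frac{\mathrm i}{m}\sum_{j,k,l}s_{jkl}u_jv_kw_l\Big).$$

Condition (C3) says that this problem cannot be solved in time $2^{O(m)}$ from $2^{\alpha m}$ samples, for some $\alpha>0$.

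**Theorem 4.** *Under Condition (C3), there is $c>0$ such that $g=p^c$ is a $K$-barrier for every $K$.*

Condition (C3) is not a standard assumption. We support it by the low-degree method (see Kunisky et al., 2022). Let $\mathbb E_1$ and $\mathbb E_0$ denote expectation under the planted and null hypotheses.

**Theorem 5.** *Consider the cubic problem with $N\le e^{m/1000}$. Let $f$ be a polynomial of total degree at most $m^2$ in the labels and their conjugates, whose coefficients are arbitrary square-integrable functions of the attributes. Then, uniformly in $f$,*

$$|\mathbb E_1f-\mathbb E_0f|\le o(1)\,(\mathrm{var}_0f)^{1/2}.$$

The degree $m^2$ is well beyond the order $m$ usually associated with running time $2^{O(m)}$. Theorem 5 is evidence for (C3), and does not prove it.

## 5. Sparse Covariance Matrices

Thresholding estimates a sparse covariance matrix efficiently (Bickel and Levina, 2008). It is rate-optimal under Bregman losses such as Stein's loss when the eigenvalues are bounded (Cai and Zhou, 2012). Our reduction also applies to this model. Let $\mathcal C_p(n)$ be defined like $\mathcal G_p(n)$, with $N(0,\Theta)$ in place of $N(0,\Theta^{-1})$.

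**Theorem 6.** *Theorems 1, 2 and 4 remain true when $\mathcal G_p(n)$ is replaced by $\mathcal C_p(n)$ in (2.2).*

Thus the rate $p\log p/n$ is also out of reach for efficient estimators of sparse covariance matrices, unless a further condition is imposed.

## 6. Conclusion

We have shown that bounded degree alone does not allow efficient estimation of a Gaussian graphical model at the minimax rate, provided that LPN or CLWE is as hard as assumed. The obstruction survives although every nodewise regression can be solved by exhaustive search.

Three questions remain open. The first is the size of the gap, since our exponents are very small and the sample covariance matrix needs order $p^2$ observations. The second is whether Theorem 4 follows from a standard assumption. The third is whether a similar barrier holds for Gaussian Bayesian networks of bounded in-degree. Our results also say nothing about graph recovery when all edges are strong.

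## Appendix

Appendix A gives five conditions and three lemmas. Appendix B proves Theorem 3, and Appendix C deduces Theorems 1, 2 and 4. Appendices D and E prove Theorems 5 and 6. Inequalities involving $m$ are asserted for all sufficiently large $m$.

### Appendix A: Technical Conditions and Useful Lemmas

**(C1)** For some $b\in(1/2,1)$, every test for LPN that runs in time $2^{m^b}$ has advantage $o(1)$.

**(C2)** For some $\alpha>0$, every test for CLWE that runs in time $2^{\alpha m}$ has advantage $o(1)$.

**(C3)** For some $\alpha>0$, every test for the cubic problem that uses at most $2^{\alpha m}$ samples and runs in time $2^{O(m)}$ has advantage $o(1)$.

**(C4)** The efficiently computable parameters $N=N(m)\ge m$ and $\varepsilon=\varepsilon(m)$ satisfy $N^{-1/2}\le\varepsilon\le(\log N)^{-8}$. Moreover, $\mathbb E\omega^j\ge0.9$ for $1\le j\le J$, where $J=\lceil32\log N/\log(1/\varepsilon)\rceil$.

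**(C5)** There are $r=o(N)$, a map $\psi(a)\in\mathbb R^r$ computable in time polynomial in $N$, and a map $\lambda(s)\in\mathbb C^r$, with $\mathbb E\|\psi(a)\|^2\le N^2$ and $\mathbb E\|\lambda(s)\|^2\le N^2$, that have the following property. Call $(a,s)$ *exceptional* if $|\chi(a,s)-\psi(a)^\top\lambda(s)|>N^{-2}$. Then $\Pr(\text{exceptional}\mid s)\le\varepsilon$ and $\Pr(\text{exceptional}\mid a)\le\varepsilon$, each with probability $1-o(N^{-2})$.

Conditions (C1)–(C3) are alternative assumptions about classical randomized algorithms, and each lower bound uses only one of them. In (C1) and (C2), the number of samples is limited only by the running time. Condition (C1) leaves a wide margin below the running time $2^{O(m/\log m)}$ of Blum et al. (2003). For CLWE, Bruna et al. (2021) gave a quantum reduction from approximating worst-case lattice problems within polynomial factors. The known algorithms for those problems take exponential time, and (C2) is the corresponding assumption. Conditions (C4) and (C5) are verified for all three problems in Appendix C.

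Below we identify $\mathbb C$ with $\mathbb R^2$.

**Lemma 1.** *Let $0<\mu\le1/4$. Let $\omega$ be symmetric on the unit circle, with $\mathbb E\omega^j\ge0.9$ for $1\le j\le J$. One can sample a variable $\zeta$, independent of $\omega$, such that:*

*(i) the law of $\omega\zeta$ is within total variation $\mu^{J/2}+e^{-1/(4\mu)}$ of $N(\mu,I_2)$;*

*(ii) the law of $\zeta$ is within total variation $\sqrt\mu$ of a rotation-invariant law.*

*Proof.* Let $\rho$ be the modulus of a $N(\mu,I_2)$ variable, and put $x=\mu\rho$. Given $\rho$, the argument of that variable has density proportional to $e^{x\cos\vartheta}$. This density equals

$$\frac1{2\pi}\Big\{1+2\sum_{j\ge1}b_j\cos j\vartheta\Big\},\qquad b_j=\frac{\mathcal I_j(x)}{\mathcal I_0(x)},$$

where $\mathcal I_j(x)=\sum_{l\ge0}(x/2)^{2l+j}/\{l!(l+j)!\}$. Comparing the series termwise gives $0\le b_j\le(x/2)^j$.

Let $\zeta$ have modulus $\rho$. If $x>\sqrt\mu$, give it a uniform argument. Otherwise draw its argument from

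$$\frac1{2\pi}\Big\{1+2\sum_{j=1}^J\frac{b_j}{\mathbb E\omega^j}\cos j\vartheta\Big\}.$$

Since $\sum_jb_j/0.9\le x\le1/2$, this is a density, and it is within total variation $x\le\sqrt\mu$ of the uniform density. This proves (ii).

Multiplication by $\omega$ multiplies the $j$-th Fourier coefficient by $\mathbb E\omega^j$. Hence, when $x\le\sqrt\mu$, the argument of $\omega\zeta$ has the correct first $J$ coefficients. The total variation error is then at most $\sum_{j>J}b_j\le\mu^{J/2}$. Finally,

$$\Pr(x>\sqrt\mu)\le\exp\{-(\mu^{-1/2}-\mu)^2/2\}\le e^{-1/(4\mu)},$$

which proves (i). ∎

**Lemma 2.** *Let $d_1,\dots,d_q$ be positive integers with sum $p$, and let $n\ge p\ge108$. There is an explicit invertible $p\times p$ matrix $A$, depending only on these numbers, with the following property. Let $\Omega$ be a symmetric $q\times q$ matrix with eigenvalues in $[p^{-8},p^8]$ and at most $d_i$ nonzero off-diagonal entries in row $i$. Put $\Omega_+=\mathrm{diag}(\Omega,I_{p-q})$. Then some $N(0,\Theta^{-1})\in\mathcal G_p(n)$ satisfies*

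$$H\{N(0,\Theta^{-1}),N(0,A\Omega_+^{-1}A^\top)\}\le1/n.$$

*Proof.* Index the coordinates by $(i,l)$ with $l\le d_i$, and view those with the same $i$ as a path. Put $h=1/(np^{20})$, and define $x=A(u^\top,v^\top)^\top$ by

$$x_{i,l}=u_i+h(v_{i,1}+\dots+v_{i,l-1}).$$

Then $A=(A_1,hA_2)$ with $\|A_1\|\le\sqrt p$ and $\|A_2\|\le p$. Also $\|A\|\le2\sqrt p$ and $\|A^{-1}\|\le3/h$.

Build a symmetric $p\times p$ matrix $\tilde\Omega$ as follows. Place $\Omega_{ii}$ on the diagonal at $(i,1)$. Place each nonzero $\Omega_{ij}$, $i<j$, between a node of path $i$ and a node of path $j$, using every node for at most one such entry. Then $A_1^\top\tilde\Omega A_1=\Omega$ and $\|\tilde\Omega\|_F=\|\Omega\|_F\le p^9$.

Let $L$ be the Laplacian of the paths, and put $\Theta=\tilde\Omega+h^{-2}L$. Its graph is a union of paths and a matching, so it has degree at most three. Since $x^\top Lx=h^2\|v\|^2$, we have

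$$\|A^\top\Theta A-\Omega_+\|_F\le3hp^{11}.$$

Therefore $\Omega_+^{-1/2}A^\top\Theta A\,\Omega_+^{-1/2}=I+\Delta$ with $\|\Delta\|_F\le3hp^{19}\le1/n$. It follows that $\Theta$ is positive definite, with condition number at most

$$(6\sqrt p/h)^2\cdot3p^{16}=108\,n^2p^{57}\le n^{60}.$$

The Kullback–Leibler divergence $\{\mathrm{tr}\,\Delta-\log\det(I+\Delta)\}/2$ is at most $\|\Delta\|_F^2$, and (2.1) completes the proof. ∎

**Lemma 3.** *Under $Q$, let $Z_1\sim N(0,\Sigma_1)$ and $Z_2\mid Z_1\sim N(BZ_1,\Sigma_2)$, with $\Sigma_1,\Sigma_2$ positive definite. Let $\hat Q$ be a nondegenerate centered Gaussian law with corresponding regression matrix $\hat B$. If $H^2(\hat Q,Q)\le1-\eta$, then*

$$\|\Sigma_2^{-1/2}(\hat B-B)\Sigma_1^{1/2}\|_F^2\le C_\eta H^2(\hat Q,Q),$$

*where $C_\eta$ depends only on $\eta$.*

*Proof.* Pass to the coordinates $\Sigma_1^{-1/2}Z_1$ and $\Sigma_2^{-1/2}(Z_2-BZ_1)$. Then $Q$ becomes $N(0,I)$ and $\hat Q$ becomes some $N(0,\Xi)$. The matrix to be bounded becomes $\Xi_{21}\Xi_{11}^{-1}$. If $\varrho_j$ are the eigenvalues of $\Xi$, then

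$$\sum_j\frac12\log\frac{1+\varrho_j}{2\sqrt{\varrho_j}}=-\log(1-H^2)\le\min\{\log(1/\eta),H^2/\eta\}.$$

Every summand is nonnegative. Hence all $\varrho_j$ lie in a compact subinterval of $(0,\infty)$ determined by $\eta$. On that interval, each summand is at least a positive constant times $(\varrho_j-1)^2$. Thus $\|\Xi-I\|_F^2\le C'_\eta H^2$ and $\|\Xi_{11}^{-1}\|\le C'_\eta$, which gives the claim. ∎

### Appendix B: Proof of Theorem 3

Steps I–III concern the planted hypothesis, under which we write $s_k=s$ and $F=(\chi(a_i,s_j))_{j,i}$. Step IV concerns the null hypothesis. Let $\pi_m$ be the infimum in the theorem.

**Step I. Construction of the graphical model.** Let $\Lambda$ have rows $\lambda(s_j)^\top$. Let $S$ agree with $F-\Lambda\Psi^\top$ at exceptional pairs and vanish elsewhere. Let $\mathcal A$ be the event that:

- each row of $S$ has at most $2\varepsilon N$ nonzero entries;
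- each column of $S$ has at most $2\varepsilon R$ nonzero entries;
- $\|\Psi\|_F^2\le N^4$ and $\|\Lambda\|_F^2\le N^5$.

By (C5), with probability $1-o(1)$ every secret and every attribute has conditional exceptional probability at most $\varepsilon$. Given such a secret, the count in its row is binomial, and exceeds $2\varepsilon N$ with probability at most $e^{-\varepsilon N/3}$. Columns are treated in the same way. Since $\varepsilon N\ge\sqrt N$, a union bound applies. Markov's inequality controls the two norms. Hence $\Pr(\mathcal A)\to1$.

Every entry of $F-S-\Lambda\Psi^\top$ has modulus at most $N^{-2}$. By (3.1), $\|\Gamma\|\le1$ and $\|\Psi^\top\Gamma^{1/2}\|\le N^{-3}$. Thus, on $\mathcal A$,

$$\|(F-S)\Gamma^{1/2}\|_F\le N^{5/2}N^{-3}+N^{3/2}N^{-2}=2N^{-1/2}. \tag{A.1}$$

Put $M=\tau S^\circ$. Let $Q$ be the law of $(W,V)$, where $V\sim N(0,\Gamma)$ and $W\mid V\sim N(MV,I_{2R})$. Its precision matrix is

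$$\Omega=\begin{pmatrix}I&-M\\-M^\top&\Gamma^{-1}+M^\top M\end{pmatrix}=T^\top\begin{pmatrix}I&0\\0&\Gamma^{-1}\end{pmatrix}T,\qquad T=\begin{pmatrix}I&-M\\0&I\end{pmatrix}. \tag{A.2}$$

On $\mathcal A$, the first $2R$ rows of $\Omega$ have at most $d_W$ nonzero off-diagonal entries, and the others have at most $d_V$. Moreover, $\|S\|_F\le N^{3/2}+N^{9/2}$. By (3.2), both $\|T\|$ and $\|T^{-1}\|$ are at most $p^2$, and $\|\Gamma^{-1}\|\le1+N^{10}\le p^4$. The eigenvalues of $\Omega$ therefore lie in $[p^{-8},p^8]$. Lemma 2 gives $P\in\mathcal G_p(n)$ with

$$H(P,Q_+)\le1/n,\qquad Q_+=N(0,A\Omega_+^{-1}A^\top). \tag{A.3}$$

**Step II. The simulated data are nearly a sample from $P$.** Condition on the attributes and secrets, and suppose that $\mathcal A$ holds. The entries $\xi_{ji}=F_{ji}\omega_{ji}\zeta_{ji}$ are independent. By Lemma 1(i) and a rotation, the law of $\xi^\circ$ is within total variation

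$$N^3\{\mu^{J/2}+e^{-1/(4\mu)}\}$$

of the law of $\mu F^\circ+Z$, where $Z$ is a standard Gaussian matrix. This distance is $o(1)$, because (C4) gives $\mu^{J/2}\le N^{-4}$ and $1/\mu\ge(\log N)^2$.

Since $\|\Gamma\|\le1$ and $N=o(n)$, the standard bound on the norm of a Gaussian matrix gives $\Pr(\|\mathbf V\|>2\sqrt n)=o(1)$. Suppose that $\xi^\circ=\mu F^\circ+Z$ and $\|\mathbf V\|\le2\sqrt n$. Given $\mathbf V$, the rows of $\mathbf W-\tau F^\circ\mathbf V$ are then independent centered Gaussian vectors with covariance

$$\frac{\mathbf V^\top\mathbf V}{4n}+I_n-\frac{\mathbf V^\top\mathbf V}{4n}=I_n.$$

Up to total variation $o(1)$, the pairs $(W_t,V_t)$ are thus an independent sample from the regression model with coefficient matrix $\tau F^\circ$. By (A.1), the Kullback–Leibler divergence of that sample from $Q^{\otimes n}$ is

$$\frac{n\tau^2}{2}\|(F-S)\Gamma^{1/2}\|_F^2\le\frac1N.$$

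Finally, (A.3) gives $H^2(P^{\otimes n},Q_+^{\otimes n})\le1/n$. Consequently, the conditional law of $(X_1,\dots,X_n)$ is within total variation $o(1)$ of $P^{\otimes n}$, uniformly on $\mathcal A$.

**Step III. Acceptance under the planted hypothesis.** By Step II, with probability at least $\pi_m-o(1)$, the event $\mathcal A$ holds and $H^2(\hat P,P)\le(1-\eta)pg/n$. In that case, (A.3) and the triangle inequality give

$$H^2(\hat P,Q_+)\le(1-\eta/2)\,pg/n\le1-\eta/2.$$

Apply $A^{-1}$, discard the block $U$, and use Lemma 3. This yields $\|(\hat M-M)\Gamma^{1/2}\|_F^2\le C_{\eta/2}\,pg/n$. By (3.2) and $g\le\varepsilon^{-1/4}$,

$$\frac{pg}{n\tau^2}=\frac{4pg}{\mu^2}\le36\,\varepsilon^{1/4}N^3.$$

Combining these bounds with (A.1), we obtain

$$\|(\hat F-F)\Gamma^{1/2}\|_F^2\le C\varepsilon^{1/4}RN, \tag{A.4}$$

where $C$ depends only on $\eta$.

Under the planted hypothesis, all $R$ rows are generated in the same way. Hence $k$ is independent of $(\hat F,F,\Gamma)$. Let $f_k^\top$ be the $k$-th row of $F$. Given (A.4), Markov's inequality shows that $\|\Gamma^{1/2}(\hat f_k-f_k)\|^2\le\varepsilon^{1/8}N$ except with probability $C\varepsilon^{1/8}$.

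Next, $\|y-f_k\|^2=\sum_i|\omega_i-1|^2$, and each summand has mean $2-2\mathbb E\omega\le0.2$. The sum is therefore at most $0.21N$ with probability $1-o(1)$. Since $\|\Gamma\|\le1$ and $\sqrt{0.21}<1/2$, the test declares "planted" with probability at least $\pi_m-o(1)$.

**Step IV. Rejection under the null hypothesis.** Let $\mathcal F$ be generated by the attributes, $k$, $\xi$, $\mathbf V$, $G$, the $U_t$, and the random choices of the estimator. Then $\hat f_k$ is $\mathcal F$-measurable, where we set it to zero if the test stops early. The pairs $(y_i,\xi_{ki})$ are independent of one another and of the other listed variables. Given $\mathcal F$, the $y_i$ are thus independent with means $\nu_i=\mathbb E(y_i\mid\xi_{ki})$.

We have $\mathbb E|\nu_i|=\mathbb E\{y_i\,\phi(y_i\zeta_{ki})\}$ for some function $\phi$ with $|\phi|\le1$. If $\zeta_{ki}$ were rotation invariant, then $y_i\zeta_{ki}$ would be independent of $y_i$, and the right side would vanish. Lemma 1(ii) therefore gives $\mathbb E|\nu_i|\le2\sqrt\mu$. Hence $\mathbb E\|\nu\|^2=o(N)$.

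Put $z=y-\nu$. Let $\Pi$ be the orthogonal projection onto the complex span of $\nu-\hat f_k$ and the columns of $\Psi$. It is $\mathcal F$-measurable and has rank at most $r+1$. By (3.1), $\Gamma\succeq I-\Pi$, so

$$\|\Gamma^{1/2}(y-\hat f_k)\|^2\ge\|(I-\Pi)z\|^2=\|z\|^2-\|\Pi z\|^2.$$

Here $\|z\|\ge\sqrt N-\|\nu\|$, and conditional independence gives $\mathbb E(\|\Pi z\|^2\mid\mathcal F)\le r+1=o(N)$. The test statistic is thus at least $N\{1-o_P(1)\}$. The test declares "planted" with probability $o(1)$, which proves the theorem. ∎

### Appendix C: Proofs of Theorems 1, 2 and 4

In each case we verify (C4), (C5) and $g\le\varepsilon^{-1/4}$. Since $p\le N^3$, the test runs in time $N^{O(K)}$. If this time is covered by the hardness assumption, Theorem 3 forces $\pi_m\to0$, which gives (2.2).

**Step I. LPN.** Choose $\beta\in(0,2b-1)$ with $\theta<2\beta/(1+\beta)$. Put

$$\varepsilon=e^{-m^\beta},\qquad x=\lceil2m^{(1+\beta)/2}\rceil,\qquad D=2x,\qquad N=m^{2D}.$$

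Condition (C4) holds, since $\mathbb E\omega^j\in\{0.9,1\}$.

Let $|a|$ denote Hamming weight, and put $\sigma=\sum_l(2a_l-1)(2s_l-1)$. Then

$$\chi(a,s)=e^{\mathrm i\pi\sigma/4}\,e^{\mathrm i\pi|a|/2}\,e^{\mathrm i\pi(2|s|-m)/4}.$$

Given either $a$ or $s$, the variable $\sigma$ is a sum of $m$ independent signs. By Hoeffding's inequality, $|\sigma|>x$ has conditional probability at most $2e^{-x^2/(2m)}\le\varepsilon$.

By the binomial theorem, the polynomial

$$\varphi(t)=e^{-\mathrm i\pi x/4}\sum_{j=0}^D\binom{t+x}{j}(e^{\mathrm i\pi/4}-1)^j$$

equals $e^{\mathrm i\pi t/4}$ at all integers $|t|\le x$. It also satisfies $|\varphi(t)|\le3(2m)^D$ for $|t|\le m$. As a function of $a$, $\varphi(\sigma)$ is a combination of the Walsh characters of degree at most $D$.

Let $\psi(a)$ list the products of these characters with $\cos(\pi|a|/2)$ and with $\sin(\pi|a|/2)$. The Walsh coefficients of $\varphi(\sigma)$ give a vector $\lambda(s)$ such that $\chi=\psi^\top\lambda$ whenever $|\sigma|\le x$. We have $\|\psi\|^2\le r\le2(m+1)^D=o(N)$. By Parseval's identity, $\|\lambda\|^2\le18(2m)^{2D}\le N^2$. Thus (C5) holds.

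Finally, $\log N=O(m^{(1+\beta)/2}\log m)$. The choice of $\beta$ gives $(\log p)^\theta=o(m^\beta)$ and $N^{O(K)}\le2^{m^b}$. This proves Theorem 1.

**Step II. CLWE and the cubic problem.** In both problems, write $\chi=e^{\mathrm it}$ with $t=t(a,s)$. For a small rational constant $\delta>0$, put

$$D=\lceil\delta m\rceil,\qquad N=\lceil(6e/\delta)^{3D}\rceil,\qquad \delta_1=\{\delta/(7e)\}^7,\qquad \varepsilon=e^{-\delta_1^2m/200}.$$

The limit of $m^{-1}\log N$ is $3\delta\log(6e/\delta)$, which tends to zero with $\delta$. We may therefore assume that $N\le e^{m/50}$. Condition (C4) holds because $J$ is bounded and $\mathbb E\omega^j=e^{-\pi j^2/m^2}$.

Let $\varphi(t)=\sum_{j\le D}(\mathrm it)^j/j!$. For fixed $s$, this is a polynomial of degree at most $3D$ in at most $3m$ standard Gaussian variables. Let $\psi$ be the orthonormal Hermite basis of these polynomials, and let $\lambda(s)$ be the coefficient vector. Then

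$$\mathbb E\|\psi\|^2=r\le\binom{3m+3D}{3D}\le(2e/\delta)^{3D}=o(N).$$

For $1\le j\le m$, we have $\mathbb Et^{2j}\le(8\pi jm)^j$ in CLWE and $\mathbb Et^{2j}\le j^j(3m)^{3j}/m^{2j}$ in the cubic problem. Both bounds are at most $(6m)^{2j}$. By Minkowski's inequality,

$$(\mathbb E\|\lambda\|^2)^{1/2}=(\mathbb E|\varphi(t)|^2)^{1/2}\le\sum_{j\le D}\frac{(6m)^j}{j!}\le\Big(\frac{6em}{D}\Big)^D\le N.$$

If $|t|\le\delta_1m$, Taylor's theorem gives

$$|e^{\mathrm it}-\varphi(t)|\le\frac{|t|^{D+1}}{(D+1)!}\le(e\delta_1/\delta)^D\le N^{-2}.$$

It remains to bound the conditional probabilities of $|t|>\delta_1m$. We use the fact that a chi-squared variable with $m$ degrees of freedom exceeds $2m$ with probability at most $e^{-0.15m}$.

In CLWE, $t\sim N(0,8\pi m)$ given $s$. Given $a$ with $\|a\|^2\le2m$, the spherical cap bound gives $\Pr(|a^\top s|>x\mid a)\le2e^{-x^2/4}$. In both cases, the conditional probability is at most $2e^{-\delta_1^2m/(32\pi)}\le\varepsilon$.

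In the cubic problem, $t$ is centered Gaussian given $a$, and also given $(s,v,w)$. In both cases, its conditional variance is distributed as $m^{-2}$ times a product of three independent chi-squared variables with $m$ degrees of freedom. This variance exceeds $8m$ with probability at most $3e^{-0.15m}$. When it does not, $|t|>\delta_1m$ has probability at most $2e^{-\delta_1^2m/16}$. This settles conditioning on $a$. For conditioning on $s$, Markov's inequality shows that, outside a set of secrets of probability $3e^{-0.075m}$,

$$\Pr(|t|>\delta_1m\mid s)\le2e^{-\delta_1^2m/16}+e^{-0.075m}\le\varepsilon.$$

All excluded sets have probability $o(N^{-2})$, so (C5) holds.

Put $c=\delta_1^2/800$. Since $p\le N^3\le e^m$, we have $p^c\le\varepsilon^{-1/4}$. For Theorem 2, choose $\delta$ so small that the running time $N^{O(K)}$ is at most $2^{\alpha m}$. For Theorem 4, choose $\delta$ so small that $N\le2^{\alpha m}$. This choice does not depend on $K$, and the running time is $2^{O(m)}$ for every $K$. ∎

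### Appendix D: Proof of Theorem 5

**Step I. Reduction to a characteristic function.** Under the null hypothesis, the monomials $y^l=\prod_iy_i^{l_i}$, $l\in\mathbb Z^N$, are orthonormal given the attributes. By the Cauchy–Schwarz inequality, it suffices to show that

$$\Upsilon=\sum_{0<\|l\|_1\le m^2}\mathbb E\,|\mathbb E_1(y^l\mid a_1,\dots,a_N)|^2\to0.$$

Let $s[w]$ be the matrix $(\sum_ls_{jkl}w_l)_{j,k}$, and put $\Phi(B)=\det(I+BB^\top/m^2)^{-1/2}$. Integrating over $u$ and $v$ gives

$$\rho_s(x):=\mathbb E_ae^{\mathrm ixt(a,s)}=\mathbb E_w\Phi(x\,s[w]).$$

This function is positive and nonincreasing in $|x|$.

Removing the noise can only increase the terms of $\Upsilon$. Write each squared modulus using two independent secrets, whose difference is distributed as $\sqrt2\,s$. The term indexed by $l$ is then at most $\mathbb E_s\prod_i\rho_s(\sqrt2\,l_i)$. Grouping the terms by the size $h$ of the support of $l$, we obtain

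$$\Upsilon\le\sum_{h=1}^{m^2}(2m^2N)^h\,\mathbb E_s\{\rho_s(1)^h\}. \tag{A.5}$$

**Step II. A bound for one matrix.** Put $m'=\lfloor m/2\rfloor$. By Anderson's inequality and the chi-squared lower tail bound, the following holds.

$(\ast)$ A shifted standard Gaussian vector in $\mathbb R^m$ lies within distance $\sqrt m/2$ of a given subspace of dimension less than $m'$ with probability at most $e^{-m/25}$.

Call $B$ *bad* if $\Phi(B)>e^{-m/150}$. Suppose that $B=B_0+\sigma G$, where $B_0$ is fixed, $G$ is standard Gaussian and $\sigma\ge\sqrt m/2$. Let $\ell_j$ be the distance from the $j$-th row of $B/m$ to the span of the earlier rows. The Gram determinant formula gives

$$\det(I+BB^\top/m^2)\ge\prod_j(1+\ell_j^2).$$

By $(\ast)$, for $j\le m'$ the event $\ell_j<1/4$ has probability at most $e^{-m/25}$ given the earlier rows. If it occurs for fewer than half of these $j$, then $\Phi(B)\le(17/16)^{-m'/4}\le e^{-m/150}$. Hence

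$$\Pr(B\text{ is bad})\le2^{m'}e^{-mm'/50}\le e^{-m^2/200}. \tag{A.6}$$

**Step III. A bound for the secret.** Draw independent $w_1,\dots,w_{m'}\sim N(0,I_m)$. Let $\mathcal E$ be the event that every $s[w_j]$ is bad and every $w_j$ is at distance at least $\sqrt m/2$ from the span of its predecessors. Given such vectors and the earlier matrices, $s[w_j]$ has the form considered in Step II. By (A.6), $\Pr(\mathcal E)\le e^{-m'm^2/200}$.

If a secret $s$ satisfies $\Pr_w(s[w]\text{ is bad})\ge2e^{-m/25}$, then $(\ast)$ gives $\Pr(\mathcal E\mid s)\ge e^{-m'm/25}$. Such secrets therefore have probability at most

$$e^{-m'm^2/200+m'm/25}\le e^{-m^3/500}.$$

Every other secret satisfies $\rho_s(1)\le e^{-m/150}+2e^{-m/25}\le e^{-m/200}$. Since $2m^2N\le e^{m/900}$, inequality (A.5) yields

$$\Upsilon\le\sum_{h=1}^{m^2}e^{mh/900}\big(e^{-mh/200}+e^{-m^3/500}\big)\to0.\qquad∎$$

### Appendix E: Proof of Theorem 6

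By Appendix C, it suffices to prove Theorem 3 for $\mathcal C_p(n)$ with a modified test. Keep $\Omega$ from (A.2) and $\Theta$ from Lemma 2, and take $P=N(0,\Theta)$. The Hellinger distance between centered Gaussian laws is unchanged when both covariance matrices are inverted. Hence (A.3) holds with $Q_+=N(0,A^{-\top}\Omega_+A^{-1})$. Under $Q=N(0,\Omega)$,

$$W\sim N(0,I_{2R}),\qquad V\mid W\sim N(-M^\top W,\Gamma^{-1}).$$

In the third step of the test, draw a standard Gaussian $2R\times n$ matrix $\mathbf W$. Declare "null" if $\|\mathbf W\|>2\sqrt n$, which has probability $o(1)$ because $R=o(n)$. Otherwise put

$$\mathbf V=-\frac{(\xi^\circ)^\top\mathbf W}{2\sqrt n}+G\Big(I_n-\frac{\mathbf W^\top\mathbf W}{4n}\Big)^{1/2}+N^3\Psi G',$$

where $G$ and $G'$ are independent standard Gaussian matrices of sizes $N\times n$ and $r\times n$. In the later steps, replace $A$ by $A^{-\top}$, and let $-\hat M^\top$ be the regression matrix of $V$ on $W$.

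The calculation in Step II of Appendix B shows that, up to total variation $o(1)$, the columns are independent with $V\mid W\sim N(-\tau(F^\circ)^\top W,\Gamma^{-1})$. The Kullback–Leibler divergence of this sample from $Q^{\otimes n}$ is again $n\tau^2\|(F-S)\Gamma^{1/2}\|_F^2/2$. Lemma 3, now with $\Sigma_1=I$ and $\Sigma_2=\Gamma^{-1}$, again bounds $\|(\hat M-M)\Gamma^{1/2}\|_F$. Steps III and IV then apply, with $\mathbf W$ and $G'$ included among the generators of $\mathcal F$. ∎
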